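\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2.4cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\A{\mathbb{A}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\TT{\mathbb{T}}
\def\OO{\mathcal{O}}\def\PP{\mathcal{P}}\def\HH{\mathcal{H}}\def\II{\mathcal{I}}
\def\EE{\mathcal{E}}\def\WW{\mathcal{W}}\def\Sg{\mathfrak{S}}
\def\bs{\backslash}\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\simi}{sim}\DeclareMathOperator{\diag}{diag}

\title[Unitary periods, endoscopy and central $L$-values]
{Unitary periods, endoscopy and central $L$-values: The case of $U(n)\subset SO(2n+1)$}
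\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study periods of cusp forms on $SO(2n+1)$ along the spherical subgroup $U(n)$, and prove two results. First, over any number field, a cuspidal representation with a generic parameter and a non-zero period is endoscopic. Its parameter splits into parts of degrees $2\lceil n/2\rceil$ and $2\lfloor n/2\rfloor$, as the conjectures of Sakellaridis and Venkatesh predict. Second, for totally definite groups, a dihedral twist of the first part has a non-zero central $L$-value. This extends one direction of Waldspurger's theorem on toric periods to every rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\textbf{Introduction}}
\subsection{General introduction}
A non-zero period of a cusp form is expected to reveal both where the form comes from and whether a special $L$-value vanishes. The first example is due to Waldspurger \cite{Wa}: if a cusp form on $SO(3)$ has a non-zero period along $U(1)$ against a character, then the corresponding twisted $L$-function does not vanish at its center.

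Sakellaridis and Venkatesh \cite{SV} turned this expectation into conjectures for spherical varieties $X=H\bs G$. In particular, the parameter of a tempered cuspidal representation with a non-zero $H$-period should factor through a subgroup $G_X^\vee$ of the dual group. This subgroup was constructed in general by Knop and Schalke \cite{KS}.

One of the infinite families in Kr\"amer's list \cite{Kr} of spherical pairs is $U(n)\subset SO(2n+1)$, whose first member is Waldspurger's pair. Its arithmetic analogue was considered by Cornut \cite{Co}. For $n\ge2$ the variety $X$ is neither symmetric nor wavefront, and
\[
G_X^\vee=Sp_{2a}(\CC)\times Sp_{2b}(\CC)\subset Sp_{2n}(\CC),\qquad a=\lceil n/2\rceil,\quad b=\lfloor n/2\rfloor .
\]
This subgroup contains a maximal torus. So the prediction imposes no condition on any single Satake parameter.

We now define the period. Let $E/F$ be a quadratic extension of number fields, and let $W^+=W\oplus Ee$ be an orthogonal sum of non-degenerate Hermitian spaces with $\dim_EW=n\ge2$. View $W^+$ as a quadratic space over $F$ and put
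\[
V=W\oplus Fe,\qquad G=SO(V),\qquad H=U(W).
\]
Let $\chi$ be an automorphic character of $U(1)$, and write $\chi(h)$ for $\chi(\det h)$. Let $\alpha$ be the automorphic induction to $GL_2$ over $F$ of the character $\chi_E(x)=\chi(x/\bar x)$. For a cusp form $\varphi$ on $G$, set
\[
\PP(\varphi)=\int_{H(F)\bs H(\A)}\varphi(h)\chi(h)\,dh .
\]
We say that a cuspidal representation $\pi$ of $G(\A)$ has the \emph{generic parameter} $\tau=\tau_1\boxplus\dots\boxplus\tau_t$ if $\pi$ and $\tau$ have the same Satake parameters almost everywhere, and the $\tau_i$ are distinct unitary cuspidal representations of general linear groups of symplectic type. In particular each $\tau_i$ is self-dual of even degree.

Much is known for neighbouring pairs. The residue method, which goes back to Jacquet--Rallis \cite{JR}, was applied to Gan--Gross--Prasad periods by Ginzburg--Jiang--Rallis \cite{GJR}, Ichino--Yamana \cite{IY} and Haan \cite{Ha}. Pollack--Wan--Zydor \cite{PWZ} applied it to several symmetric pairs. Lu and Xi \cite{LX} studied the non-symmetric pair $Sp_{2n}\subset GL_{2n+1}$, whose periods vanish on cusp forms. For $U(n)\subset SO(2n+1)$ we know of no earlier result on the parameters of distinguished cusp forms beyond the range of accidental isomorphisms. We prove the following.

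\begin{main}
Let $\pi$ be an irreducible cuspidal automorphic representation of $G(\A)$ with generic parameter $\tau$. Suppose that $\PP$ is non-zero on $\pi$.
\begin{enumerate}
\item There is a decomposition $\tau=\tau'\boxplus\tau''$ with $\deg\tau'=2a$ and $\deg\tau''=2b$.
\item If $F$ is totally real and $V$ is totally definite, the decomposition can be chosen so that
\[
L(\tfrac12,\tau'\times\alpha)\neq0 .
\]
\end{enumerate}
\end{main}

In particular, all $U(n)$-periods vanish on $\pi$ when $\tau$ is cuspidal. Some comments on the proof are in order.

\begin{rem}
Part (i) holds for every $F$, $E$, $V$ and $\chi$, and its proof uses no trace formula. Part (ii) uses Arthur's classification \cite{Ar} for split symplectic groups once, in Lemma \ref{hol}, and so inherits the prerequisites of that work.
\end{rem}

\begin{rem}
For part (i) we place $G$ between $G^-=SO(W)$ and $G^+=SO(W^+)$. The variety $X$ is induced from $H\bs G^-$, and it is also homogeneous under $G^+$. The period therefore has one spectral expansion on $G^-$ and another on $G^+$. A linear relation among the Kneser neighbour operators of the three groups (Proposition \ref{kneser}) links the two expansions, and each of them supplies one part of $\tau$.
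\end{rem}

\begin{rem}
For part (ii) we use the residue method. As in \cite{IY,Ha}, the period of an Eisenstein series is controlled by a local argument at one unramified place. In those papers the argument shows that the period vanishes identically. When $\alpha$ is cuspidal this is not available to us, because our Eisenstein series is induced from a Speh representation and the open orbit can contribute. Instead we show that a unitary similitude acts with opposite signs on the period and on the contribution of the closed orbit, so that they cannot cancel (Proposition \ref{sign}).
\end{rem}

The plan is the following. Section 2 fixes notation, and Section 3 treats convergence and spectral expansions. Section 4 proves the relation among Kneser operators. In Section 5 we deduce a relation among Hecke eigenvalues, and in Section 6 a relation among parameters. Sections 7 and 8 prepare the residue method, which is carried out in Section 9. The Main Theorem is proved in Section 10.

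\subsection{Some related problems}
We leave two questions open.
\begin{enumerate}
\item Part (ii) should hold for every $V$. By our method this requires Theorem \ref{central} for residual representations, and without its archimedean hypothesis.
\item We do not prove a converse. One expects that, subject to local conditions, every decomposition with $L(\frac12,\tau'\times\alpha)\ne0$ gives rise to a non-zero period.
\end{enumerate}

\section{\textbf{General notation}}
Let $\A$ be the adele ring of $F$ and $\eta$ the quadratic character attached to $E/F$. Put $[L]=L(F)\bs L(\A)$ for an $F$-group $L$. At a finite place $v$, we write $\OO$, $\varpi$ and $q=q_v$ for the integers, a uniformizer and the order of the residue field. The symbols $\times$ and $\rtimes$ denote normalized parabolic induction.

Write $E=F(\sqrt d)$. A Hermitian space $U$ is a quadratic space over $F$ under $\la x,y\ra=\frac12\mathrm{Tr}_{E/F}(x,y)$. Multiplication by $\sqrt d$ is a skew-adjoint operator $J$ with $J^2=d$. Let $G_U$ be the special orthogonal group of $U$, let $H_U\subset G_U$ be its unitary group, and put
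\[
\PP_U(f)=\int_{[H_U]}f(h)\chi(h)\,dh .
\]
Put $W^-=W$, $G^\pm=G_{W^\pm}$, $H^+=H_{W^+}$ and $e'=Je$. Then $G$ and $H$ are the stabilizers of $e'$ in $G^+$ and $H^+$. By Witt's theorem, $H^+$ is transitive on the vectors of the same length as $e'$. Hence
\begin{equation}\label{same}
H(R)\bs G(R)=H^+(R)\bs G^+(R)\qquad\text{for } R=F,\ F_v,\ \A .
\end{equation}

Fix an $\OO_E$-lattice $\Lambda^-\subset W$, and put $\Lambda=\Lambda^-\oplus\OO_Fe$ and $\Lambda^+=\Lambda^-\oplus\OO_Ee$. A finite place $v$ is \emph{good} if $2d$ is a unit, $\Lambda_v^+$ is self-dual and $\chi_v$ is unramified. The stabilizers $K_v^-,K_v,K_v^+$ of the three lattices are then hyperspecial, and \eqref{same} also holds for $R=\OO$.

The representation $\alpha$ is self-dual and tempered, with central character $\eta$. It is cuspidal if $\chi^2\ne1$. Otherwise $\alpha=\mu\boxplus\mu\eta$, where $\mu^2=1$ and $\chi_E=\mu\circ N_{E/F}$. At a good place the trace of its Satake parameter is
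\[
\tr\alpha_v=\chi(\varpi,\varpi^{-1})+\chi(\varpi^{-1},\varpi)\ \text{ if $v$ splits},\qquad \tr\alpha_v=0\ \text{ if $v$ is inert}.
\]

For an unramified representation $\sigma_v$ of a classical or general linear group, $c(\sigma_v)$ is the multiset of eigenvalues of its Satake parameter in the standard representation. We regard it as an element of the group ring $\ZZ[\CC^\times]$.

Two self-dual lattices $M,M'$ in a quadratic space over $F_v$ are \emph{neighbours} if $[M:M\cap M']=q$. Summation over neighbours is a self-adjoint Hecke operator, attached to the minuscule coweight $(1,0,\dots,0)$. In dimension $m$ it acts on the spherical vector of $\sigma_v$ by
\begin{equation}\label{satake}
q^{m/2-1}\tr c(\sigma_v).
\end{equation}
We denote these operators for $G^-,G,G^+$ by $T_v^-,T_v,T_v^+$.

Let $\Pi,\Pi'$ be unitary cuspidal representations of general linear groups. The exponents of every $\Pi_v$ lie in $(-\frac12,\frac12)$. By \cite{LRS} there is $\theta<\frac12$, depending only on the degree, such that
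\begin{equation}\label{lrs}
q^{-\theta}\le|z|\le q^{\theta}\qquad(z\in c(\Pi_v)).
\end{equation}
By \cite{JS,Sh}, the function $L^S(s,\Pi\times\Pi'^\vee)$ has a simple pole at $s=1$ if $\Pi\simeq\Pi'$, and is finite and non-zero there otherwise.

\section{\textbf{Periods of square-integrable functions}}
Let $U$ be a Hermitian space of dimension $m\ge2$ and Witt index $r$. A maximal split torus of $H_U$ has logarithmic coordinates $x_1,\dots,x_r$. It embeds in a maximal split torus of $G_U$ as $(x_1,x_1,\dots,x_r,x_r)$. Put $y_j=x_j-x_{j+1}$, with $x_{r+1}=0$. On a Siegel set $\Sg$ of $H_U(\A)$ all the $y_j$ are bounded below.

Let $\delta_H$ and $\delta_G$ be the modulus characters of the minimal parabolic subgroups of $H_U$ and $G_U$. Then $\log\delta_H=\sum_i(2m+2-4i)x_i$ and $\frac12\log\delta_G=\sum_i(2m+1-4i)x_i$. Thus
\begin{equation}\label{mod}
\delta_G^{1/2}\delta_H^{-1}=e^{-(x_1+\dots+x_r)}=e^{-\sum_j jy_j}.
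\end{equation}

Fix an open compact subgroup $K_f\subset G_U(\A_f)$, hyperspecial outside a finite set $S$. Put $\HH=L^2([G_U])^{K_f}$, and let $\HH^\infty$ be its Fr\'echet space of smooth vectors. Let $\mathcal S_U$ be the space of smooth functions $\Phi$ on $G_U(\A)$, compactly supported modulo $H_U(\A)$, with $\Phi(hg)=\chi(h)\Phi(g)$. Put
\[
\Theta_\Phi(g)=\sum_{\gamma\in H_U(F)\bs G_U(F)}\Phi(\gamma g).
\]

\begin{lem}\label{conv}
The integral $\PP_U$ converges absolutely and is continuous on $\HH^\infty$. If $\Phi\in\mathcal S_U$ is fixed by $K_f$, then $\Theta_\Phi\in\HH^\infty$.
\end{lem}

\begin{proof}
Let $B\subset G_U(\A)$ be a compact neighbourhood of $1$. For $g\in\Sg$, the fibres of $gB\to[G_U]$ have $O(\delta_G)$ elements. By the Sobolev inequality, $|f|\le\delta_G^{1/2}p(f)$ on $\Sg$ for a continuous seminorm $p$ on $\HH^\infty$. The first claim now follows from \eqref{mod}.

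Choose a non-negative $b\in C_c^\infty(G_U(\A))$ with $|\Phi(g)|\le\int_{H_U(\A)}b(hg)\,dh$. For non-negative $u\in L^2([G_U])$, the first claim gives
\[
\int_{[G_U]}|\Theta_\Phi|\,u\le\int_{[H_U]}R(b)u\ll\|u\|_2 .
\]
So $\Theta_\Phi$ is square-integrable. The same applies to its derivatives.
\end{proof}

Let $\TT$ be the algebra generated by the neighbour operators outside $S$. Let $\mathfrak z$ be the center of the enveloping algebra of $G_U(F_\infty)$.

\begin{lem}\label{finite}
Let $\lambda$ be a continuous linear form on $\HH^\infty$, and let $\mathcal U\subset\HH^\infty$ be a subspace stable under $G_U(F_\infty)$ and $\TT$. Suppose that $\lambda(I\mathcal U)=0$ for an ideal $I\subset\mathfrak z$ of finite codimension. Then for $f\in\mathcal U$ we have
\[
\lambda(tf)=\sum_\xi\xi(t)\lambda(f_\xi)\qquad(t\in\TT),
\]
where $\xi$ runs over finitely many characters of $\TT$. Each $f_\xi$ is a smooth $\xi$-eigenvector in a finite sum of irreducible subrepresentations of $L^2([G_U])$, and is not orthogonal to $f$.
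\end{lem}

\begin{proof}
Let $\mathcal N$ be the closure of $I\mathcal U$ in $\HH$. Both $\mathcal N$ and $\mathcal N^\perp$ are stable under $G_U(F_\infty)$ and $\TT$. For $b\in C_c^\infty(G_U(F_\infty))$, the form $\lambda\circ R(b)$ is continuous on $\HH$ and kills $I\mathcal U$, so it kills $\mathcal N$. Letting $b$ run through an approximate identity, we see that $\lambda$ kills $\mathcal N\cap\HH^\infty$.

Let $f_0$ be the projection of $f$ to $\mathcal N^\perp$. It is smooth, and $\lambda(tf)=\lambda(tf_0)$. For $z\in I$, the vector $zf_0$ is the projection of $zf\in\mathcal N$, hence zero. By Harish-Chandra's finiteness theorem, the vectors of $\HH^\infty$ killed by $I$ lie in a finite sum of irreducible subrepresentations of $L^2([G_U])$. Take the $f_\xi$ to be the non-zero $\TT$-eigencomponents of $f_0$. They are mutually orthogonal and lie in $\mathcal N^\perp$, so $\la f,f_\xi\ra=\|f_\xi\|^2$.
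\end{proof}

\section{\textbf{A relation among Kneser operators}}
Fix a good place and omit it from the notation. Call a self-dual lattice in $W^\pm$ \emph{stable} if it is an $\OO_E$-module. The stable lattices are the translates $h\Lambda^\pm$ with $h$ unitary. Put $\phi(h\Lambda^\pm)=\chi(h)$, and put $\phi(M)=0$ if $M$ is not stable.

Define $\Phi(g)=\phi(g\Lambda^+)$ for $g\in G^+$. For $g\in G$ define
\[
\Phi^-(g)=\begin{cases}\sum_N\phi(N)&\text{if } e\in g\Lambda,\\ 0&\text{otherwise,}\end{cases}
\]
where $N$ runs over the neighbours of $g\Lambda\cap W$ in $W$.

\begin{prop}\label{kneser}
As functions on $G$,
\[
T^+\Phi=(q+1)\,T\Phi+q^n(\tr\alpha)\,\Phi-q\,\Phi^- .
\]
\end{prop}

\begin{proof}
Let $g\in G$, $L=g\Lambda$ and $M=g\Lambda^+=L\oplus\OO e'$. Let $A^+$ be the sum of $\phi(M')$ over the stable neighbours $M'$ of $M$, and let $A$ be the sum over those containing $e'$. Then $T^+\Phi(g)=A^+$ and $T\Phi(g)=A$.

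If $e\in L$, the stable neighbours containing $e'$ are the lattices $N\oplus\OO_Ee$, with $N$ a stable neighbour of $L\cap W$. So $\Phi^-(g)=A$ in this case. If $e\notin L$, then $\Phi(g)=\Phi^-(g)=0$. We must therefore prove
\begin{equation}\label{count}
A^+=A+q^n(\tr\alpha)\phi(M)\ \text{ if } e\in L,\qquad A^+=(q+1)A\ \text{ if } e\notin L .
\end{equation}

Suppose first that $M$ is stable, so that $e\in L$. In the inert case $M$ has no stable neighbour, because no $\OO_E$-module has $q$ elements. In the split case $M=M_1\oplus M_1^\vee$. Its stable neighbours correspond to the sublattices and the superlattices of $M_1$ of index $q$. Hence
\[
A^+=\frac{q^{n+1}-1}{q-1}(\tr\alpha)\phi(M),\qquad A=\frac{q^{n}-1}{q-1}(\tr\alpha)\phi(M)
\]
in both cases, which gives \eqref{count}.

Now suppose that $M$ is not stable. We may assume that it has a stable neighbour $M'$. Put $M^\flat=M\cap JM$. The form $\la Jx,y\ra$ modulo $\OO$ is alternating and non-degenerate on $M/M^\flat\ne0$. The image of $M\cap M'$ is isotropic for this form and has index at most $q$. It follows that $M/M^\flat\simeq(\OO/\varpi)^2$, and that $M\cap M'$ is the preimage of a line.

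Conversely, let $N$ be the preimage of a line. Then $N+JN$ is an integral $\OO_E$-lattice, and $(N+JN)/M^\flat\simeq\OO_E/\varpi$. So $N+JN$ is self-dual, and it is the only stable neighbour meeting $M$ in $N$.

Thus $M$ has exactly $q+1$ stable neighbours, indexed by the lines in $M/M^\flat$. The function $\phi$ is constant on them. In the inert case it equals $1$, and in the split case their first components all contain that of $M^\flat$ with index $q$.

Finally, $e'\in M^\flat$ if and only if $e\in L$. So $e'$ lies in all $q+1$ of these neighbours if $e\in L$, and in exactly one of them otherwise. This proves \eqref{count}.
\end{proof}

\section{\textbf{Comparison of two spectral expansions}}
We need a form of the linear independence of multiplicative functions (cf.\ \cite{KMP}).

\begin{lem}\label{indep}
Let $u_i$ and $w_j$ be finitely many complex functions on an infinite set, and let $b_i,c_j\in\CC$ with $\sum_ib_i\ne0$. Suppose that
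\[
\sum_ib_i\prod_{v\in\Sigma}u_i(v)=\sum_jc_j\prod_{v\in\Sigma}w_j(v)
\]
for every finite subset $\Sigma$. Then some $u_i$ and some $w_j$ agree outside a finite set.
\end{lem}

\begin{proof}
Suppose not. Group the indices $i$ according to agreement of the $u_i$ outside a finite set, and choose a class $C$ with $\sum_{i\in C}b_i\ne0$. Let $w$ run over the $w_j$ and the $u_i$ with $i\notin C$. Choose distinct points $v_w$ such that the $u_i$ with $i\in C$ have a common value at $v_w$ different from $w(v_w)$.

The polynomial $Q=\prod_w(X_{v_w}-w(v_w))$ has degree at most one in each variable. Hence $\sum b_iQ(u_i)=\sum c_jQ(w_j)$. The right side is zero and the left side is not.
\end{proof}

\begin{thm}\label{traces}
Let $\pi$ be an irreducible cuspidal representation of $G(\A)$ on which $\PP$ is non-zero. Then there are irreducible subrepresentations $\sigma^\pm\subset L^2([G^\pm])$, with $\PP_{W^\pm}$ non-zero on $\sigma^\pm$, such that for almost all $v$
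\begin{equation}\label{trace}
\tr c(\sigma_v^+)+\tr c(\sigma_v^-)=(q^{1/2}+q^{-1/2})\tr c(\pi_v)+\tr\alpha_v .
\end{equation}
\end{thm}

\begin{proof}
We work with the smooth vectors of $\pi$. Fix $\varphi\in\pi$ with $\PP(\varphi)\ne0$. By \eqref{same} we may view $\mathcal S=\mathcal S_{W^+}$ as a space of functions on $G(\A)$. For $\Psi\in\mathcal S$ put
\[
\ell(\Psi)=\int_{[G]}\Theta_\Psi(g)\varphi(g)\,dg=\int_{H(\A)\bs G(\A)}\Psi(g)\,\PP(R(g)\varphi)\,dg .
\]
For $b\in C_c^\infty(G(\A))$ put $\Psi_b(g)=\int_{H(\A)}b(hg)\chi(h)^{-1}dh$. Then $\ell(\Psi_b)=\PP(R(b)\varphi)$.

Choose $S$ so that every $v\notin S$ is good and $\varphi$ is fixed by $K^S=\prod_{v\notin S}K_v$. Give $K_v$ and $K_v\cap H(F_v)$ volume one for $v\notin S$. Choose $b=b_S\otimes1_{K^S}$ such that $\varphi'=R(b)\varphi$ has a non-zero period. Then $\Psi=\Psi_b$ has $\ell(\Psi)\ne0$, and its component at $v\notin S$ is the function $\Phi_v$ of Section 4.

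Write the double coset of $T_v^-$ as $\bigsqcup\gamma K_v^-$. Replacing $1_{K_v}$ by $\sum_\gamma1_{\gamma K_v}$ in $b$ replaces $\Phi_v$ by $\Phi_v^-$. Indeed, the new function is right $K_v$-invariant and supported on $G^-(F_v)K_v$. Its value at $g\in G^-(F_v)$ is the integral of $\chi(h)^{-1}$ over the $h$ for which $h^{-1}\Lambda_v^-$ is a neighbour of $g\Lambda_v^-$.

Let $t_v$ be the eigenvalue of $T_v$ on $\varphi$, and put $p_v=(q_v+1)t_v+q_v^n\tr\alpha_v$. For a finite set $\Sigma$ of places outside $S$, put $T^\pm_\Sigma=\prod_{v\in\Sigma}T_v^\pm$. Proposition \ref{kneser} gives
\begin{equation}\label{two}
\ell(T_\Sigma^+\Psi)=\sum_{\Sigma'\subset\Sigma}\ \prod_{v\in\Sigma\setminus\Sigma'}p_v\prod_{v\in\Sigma'}(-q_v)\cdot\PP(T_{\Sigma'}^-\varphi').
\end{equation}

We expand both sides by Lemma \ref{finite}. Since $H$ is spherical in $G$ \cite{Kr}, the finite multiplicity theorem \cite[Theorem A]{KO} shows that
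\[
\Hom_{H(F_\infty)}(\pi_\infty,\chi^{-1})=\Hom_{G(F_\infty)}\big(\pi_\infty,C^\infty(H(F_\infty)\bs G(F_\infty),\chi^{-1})\big)
\]
is finite-dimensional. The center $\mathfrak z^-$ for $G^-$ acts on the first space, because it commutes with $H(F_\infty)$. By \eqref{same}, the center $\mathfrak z^+$ for $G^+$ acts on the second. Take annihilators, and transpose the second one. We get ideals $I^\pm\subset\mathfrak z^\pm$ of finite codimension with $\PP(I^-\pi)=0$ and $\ell(I^+\mathcal S)=0$.

For $G^+$, take $\lambda^+(f)=\int_{[G]}f\varphi$, and let $\mathcal U$ be the space of theta series of a suitable fixed level. The form $\lambda^+$ is continuous because $\varphi$ decreases rapidly. For $G^-$, take $\lambda^-=\PP_W$, and let $\mathcal U$ consist of the restrictions to $[G^-]$ of the vectors of $\pi$ of a suitable fixed level under $G^-(\A_f)$. Lemmas \ref{conv} and \ref{finite} give finite expansions
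\[
\ell(T_\Sigma^+\Psi)=\sum_i\lambda^+(f_i^+)\prod_{v\in\Sigma}\xi_i^+(T_v^+),\qquad
\PP(T_\Sigma^-\varphi')=\sum_j\PP_W(f_j^-)\prod_{v\in\Sigma}\xi_j^-(T_v^-).
\]
Discard the $j$ with $\PP_W(f_j^-)=0$. The right side of \eqref{two} becomes
\[
\sum_j\PP_W(f_j^-)\prod_{v\in\Sigma}\big(p_v-q_v\,\xi_j^-(T_v^-)\big).
\]
By Lemma \ref{indep} there are $i$ and $j$ with $\xi_i^+(T_v^+)+q_v\xi_j^-(T_v^-)=p_v$ for almost all $v$.

Let $\sigma^-$ be an irreducible summand, with non-zero period, of the representation generated by $f_j^-$. Unfolding $\la\Theta_\Psi,f_i^+\ra\ne0$ shows that a translate of $\overline{f_i^+}$ has a non-zero period. Let $\sigma^+$ be a corresponding irreducible summand. Its Hecke eigenvalues are given by $\xi_i^+$, since they are real. Dividing by $q^n$ and using \eqref{satake}, we obtain \eqref{trace}.
\end{proof}

\section{\textbf{From traces to parameters}}
Let $\mathcal R$ be the free abelian group on the cuspidal representations, unitary or not, of all the groups $GL_m(\A)$. By linearity, an element $\psi\in\mathcal R$ has a degree, and has a Satake parameter $c_v(\psi)\in\ZZ[\CC^\times]$ for almost all $v$.

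The next lemma follows from Y.~Jiang's proof \cite{Ji} of Hypothesis H. We give a short direct argument, which borrows his idea of detecting powers by characters.

\begin{lem}\label{smo}
If $\psi\in\mathcal R$ and $\tr c_v(\psi)=0$ for almost all $v$, then $\psi=0$.
\end{lem}

\begin{proof}
Suppose $\psi\ne0$. After a twist, $\psi=\psi_0+\psi_1$, where $\psi_0=\sum m_i\Pi_i\ne0$ with the $\Pi_i$ unitary and distinct, and $\psi_1$ involves only twists of unitary representations by $|\cdot|^y$ with $y>0$. Let $b_j(v)$ be the $j$-th power sum of $c_v(\psi_0)$. For a Hecke character $\xi$ of finite order, Rankin--Selberg theory gives
\[
\sum_{v\notin S}\sum_{j\ge1}\frac{|b_j(v)|^2\xi(\varpi_v)^j}{jq_v^{js}}=N(\xi)\log\frac1{s-1}+O(1)\quad(s\to1^+),
\qquad N(\xi)=\sum_{\Pi_i\otimes\xi\simeq\Pi_{i'}}m_im_{i'} .
\]
Note that $N(1)>0$. The self-twists of $\Pi_i$ have bounded order and are unramified wherever $\Pi_i$ is. So they are finite in number, and $N(\xi)=0$ for all but finitely many $\xi$.

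Let $p$ be a prime, and average the formula over a finite group $C$ of characters of exponent $p$. The average of $\xi(\varpi_v)^j$ is $0$ or $1$, and it is $1$ when $p\mid j$. Since $C$ can be taken arbitrarily large, the terms with $p\mid j$ contribute $o(\log\frac1{s-1})$ to the sum for $\xi=1$.

By \eqref{lrs}, the terms with $j$ above a fixed bound contribute $O(1)$. So do the terms with $j=1$, because $b_1(v)=-\tr c_v(\psi_1)$ and Rankin--Selberg series converge for $s>1$. Hence $N(1)=0$, a contradiction.
\end{proof}

\begin{lem}\label{transfer}
Let $\sigma$ be an irreducible automorphic representation of an even special orthogonal group. There is $\psi\in\mathcal R$ with $c_v(\psi)=c(\sigma_v)$ for almost all $v$, in which only the characters $|\cdot|^j$ with $j\in\ZZ$ can have negative coefficients.
\end{lem}

\begin{proof}
Passing to the cuspidal support, we may assume that $\sigma$ is cuspidal. Let the quadratic space have dimension $2m$ and discriminant character $\epsilon$. Choose a cuspidal representation of the full orthogonal group lying over $\sigma$. By Rallis \cite{Ra}, it has a non-zero theta lift to some $Sp_{2r}$, and the first such lift is cuspidal. Let $\vartheta$ be an irreducible summand of that lift. The unramified theta correspondence \cite{Ku} gives
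\begin{equation}\label{theta}
c(\sigma_v)=\epsilon(\varpi)\,c(\vartheta_v)\pm\{q^j:\ j\in\ZZ,\ |2j|<|2m-2r-1|\},
\end{equation}
where $\epsilon(\varpi)$ scales the eigenvalues and the sign is that of $2m-2r-1$. By Cai--Friedberg--Kaplan \cite{CFK}, every cuspidal representation of $Sp_{2r}(\A)$ has almost everywhere the Satake parameters of an isobaric representation of $GL_{2r+1}(\A)$. Apply this to $\vartheta$.
\end{proof}

\begin{prop}\label{split}
In Theorem \ref{traces}, suppose that $\pi$ has the generic parameter $\tau$. Put $\sigma=\sigma^+$ if $n$ is odd, and $\sigma=\sigma^-$ if $n$ is even. Then $\tau=\tau'\boxplus\tau''$ with $\deg\tau'=2a$, and
\[
c(\sigma_v)=c_v(\tau'|\cdot|^{1/2}+\tau'|\cdot|^{-1/2})\quad\text{for almost all } v .
\]
\end{prop}

\begin{proof}
Attach $\psi^\pm$ to $\sigma^\pm$ by Lemma \ref{transfer}. By Lemma \ref{smo} and \eqref{trace}, the $\psi^\pm$ are self-dual and
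\[
\psi^++\psi^-=\tau|\cdot|^{1/2}+\tau|\cdot|^{-1/2}+\alpha .
\]
The representations $\tau_i|\cdot|^{1/2}$ and $\tau_i|\cdot|^{-1/2}$ are dual to each other. So they have the same coefficient in $\psi^\pm$, and it is non-negative. Hence $\tau=\tau^+\boxplus\tau^-$ and
\[
\psi^\pm=\tau^\pm|\cdot|^{1/2}+\tau^\pm|\cdot|^{-1/2}+\alpha^\pm,\qquad\alpha^++\alpha^-=\alpha ,
\]
where $\alpha^\pm$ involves only constituents of $\alpha$ and characters $|\cdot|^j$ with $j\in\ZZ$.

The eigenvalues occurring in $c_v(\alpha^\pm)$ have absolute value in $q^\ZZ$. By \eqref{lrs}, those in the rest of $c_v(\psi^\pm)$ do not. Since $c(\sigma_v^\pm)$ is a true multiset, so is $c_v(\alpha^\pm)$. Therefore $0\le\deg\alpha^\pm\le2$.

The degrees of $\tau^\pm$ are even, so $\deg\alpha^\pm\equiv\deg\psi^\pm\pmod4$. For the sign chosen in the statement, $\deg\psi^\pm=4a$. For that sign $c_v(\alpha^\pm)$ is thus empty, and we take $\tau'=\tau^\pm$.
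\end{proof}

\section{\textbf{A period of a Speh representation}}
Let $\kappa$ be a cuspidal constituent of $\alpha$, and let $k\in\{1,2\}$ be its degree. Let $\beta$ be the residual representation of $GL_{2k}(\A)$ that is a quotient of $\kappa|\cdot|^{1/2}\times\kappa|\cdot|^{-1/2}$. Embed $GL_k(\A_E)$ in $GL_{2k}(\A)$.

\begin{lem}\label{speh}
The integral
\[
\int_{\A^\times GL_k(E)\bs GL_k(\A_E)}\varphi(h)\chi_E(\det h)\,dh
\]
converges absolutely and is non-zero on $\beta$.
\end{lem}

\begin{proof}
If $k=1$, then $\beta=\kappa\circ\det$ and the integrand is constant. Let $k=2$, so that $\kappa=\alpha$.

Let $R\simeq\mathrm{End}_F(E)$ be the unipotent radical of the stabilizer in $GL_4$ of the first line in $E^2$. Let $N\simeq E$ be its intersection with $GL_2(E)$. Let $c\in\mathrm{End}_F(E)$ be the conjugation, and put $\underline t=\diag(t,1)$. For a non-trivial character $\psi$ of $F\bs\A$, set
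\[
\WW(g)=\int_{[R]}\varphi(Xg)\psi(-\tr Xc)\,dX .
\]
This coefficient is non-zero on $\beta$ by \cite{JL}. The orthogonal complement of $E$ in $\mathrm{End}_F(E)$ is $Ec$. So the constant terms along $N$ and $R$ are related by
\[
\varphi_N(h)=\varphi_R(h)+\sum_{t\in E^\times}\WW(\underline th).
\]

\emph{The unramified places.} Let $v$ lie outside a large finite set $S$, and write $\alpha_v=\kappa_1\times\kappa_2$. Then $\beta_v=(\kappa_1\circ\det)\times(\kappa_2\circ\det)$. Only the open Bruhat cell supports our character of $R$. So the Jacquet integral is the unique local functional, and the stabilizer $GL_2$ of the character acts on it by $\eta_v\circ\det$. In particular $\WW$ is left invariant under $\diag(\bar z,z)$ for $z\in E_v^\times$. By weak approximation, this holds for all $z\in\A_E^\times$.

Apply the Jacquet integral to the spherical Godement section. For $g\in GL_2(F_v)$ we get
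\[
\WW_v(\diag(g,1))=\kappa_1(\det g)|\det g|\int_{GL_2(F_v)}1_{M_2(\OO)}(xg)\,1_{M_2(\OO)}(x^{-1})\,(\kappa_1\kappa_2^{-1})(\det x)\,dx .
\]
Put $z_i=\kappa_i(\varpi)$. For $t\in E_v^\times$, this says that $\WW_v(\underline t)=|t|_E\sum_Lz_1^{l(L/t\OO_E)}z_2^{l(\OO_E/L)}$. Here $L$ runs over the $\OO$-lattices with $t\OO_E\subset L\subset\OO_E$, and $l$ denotes length.

Write $t\OO_E=\varpi^j\mathfrak b$ with $\mathfrak b$ a primitive ideal of norm $q^i$. There are at most $2(i+2j+1)q^j$ such lattices $L$. Separating the terms $(i,j)=(0,0),(1,0),(0,1)$, we obtain for $\mathrm{Re}\,s\ge4/5$
\[
\int_{E_v^\times}\WW_v(\underline t)\chi_E(t)|t|_E^{s-1}d^\times t=1+(\tr\alpha_v)^2q^{-s}+\eta(\varpi)q^{1-2s}+O(q^{-6/5}).
\]
For $S$ large, the product $Z^S(s)$ of these integrals is therefore $L^S(s,\alpha\times\alpha)L^S(2s-1,\eta)$ times a function holomorphic and non-zero at $s=1$. So $Z^S$ has a pole at $s=1$.

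\emph{The global integral.} Define a function on $PGL_2(E)\bs PGL_2(\A_E)$ by
\[
\varphi'(h)=\int_{\A^\times E^\times\bs\A_E^\times}\varphi(zh)\chi_E(\det zh)\,dz .
\]
For $t\in\A^\times$ we have $\varphi_R(\underline tg)=\eta(t)|t|_E^{1/2}\varphi_R(g)$. Hence $\varphi$ is $O(|t|_E^{1/2})$ on a Siegel set, which gives the convergence. It also shows that $\varphi_R$ drops out when $\varphi_N'(\underline th)$ is integrated over the idele classes $t$ of norm one. What remains decreases rapidly in the cusp.

We can thus unfold as in Zagier \cite{Za}. Let $f_s$ be a holomorphic section for $PGL_2$ over $E$, with $f_s(\underline th)=|t|_E^sf_s(h)$. Let $\EE(f_s)$ be its Eisenstein series, $\Lambda^T$ the truncation at height $T$, and $M$ the intertwining operator. With $u$ running over the maximal compact subgroup and $\mathrm{Re}\,s$ large, we have
\begin{align*}
Z(s,\varphi,f)&:=\int f_s(u)\int_{\A_E^\times}\WW(\underline tu)\chi_E(t\det u)|t|_E^{s-1}d^\times t\,du\\
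&=\int\varphi'\cdot\Lambda^T\EE(f_s)+\int_{|t|_E>T}\varphi_N'\cdot(f_s+Mf_s).
\end{align*}
In the last integral one integrates first over the classes of norm one. The residues of $\EE(f_s)$ and $Mf_s$ at $s=1$ are the same constant. So $Z$ has at most a simple pole at $s=1$, with residue a multiple of $\int\varphi'$. It remains to produce a pole.

\emph{The places in $S$.} Start with $\varphi$ unramified outside $S$ and with $\WW(1)\ne0$. Convolution with a Schwartz function on $R(F_S)$ multiplies $\WW(\underline t)$ by the value of its Fourier transform at $ct$. So we can arrange that $\WW(\underline t)$ has compact support in $E_S^\times$, and that the entire function
\[
Z_S(s)=\int_{E_S^\times}\WW(\underline t)\chi_E(t)|t|_E^{s-1}d^\times t
\]
is non-zero at $s=1$.

Let $N^-$ be opposite to $N$. By the Dixmier--Malliavin theorem, $\varphi$ is a finite sum of convolutions of smooth vectors $\varphi_i$ with functions $b_i\in C_c^\infty(N^-(E_S))$. Let $f_i$ be the section that is spherical outside $S$, and at $S$ is supported on the open cell and equals $b_i$ on $N^-(E_S)$. Then $\sum_iZ(s,\varphi_i,f_i)$ is a non-zero constant times $Z_S(s)Z^S(s)$, which has a pole at $s=1$.
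\end{proof}

\section{\textbf{Local results}}
In this section and the next, $U$ is a Hermitian space of even dimension $2a\ge2$, and $\rho$ is an isobaric sum of self-dual unitary cuspidal representations of even degree. We let $\sigma$ be an irreducible cuspidal representation of $G_U(\A)$ such that
\begin{equation}\label{hyp}
\PP_U|_\sigma\ne0,\qquad c(\sigma_v)=c_v(\rho|\cdot|^{1/2}+\rho|\cdot|^{-1/2})\ \text{ for almost all } v .
\end{equation}
Let $U'=Y\oplus U\oplus Y^*$, where $Y$ and $Y^*$ are dual isotropic $E$-spaces of dimension $k$. Put $G'=G_{U'}$ and $H'=H_{U'}$. Let $P$ be the stabilizer of $Y$ in $G'$, and put $P_H=P\cap H'$. Their Levi subgroups are $GL_{2k}\times G_U$ and $M_H=\mathrm{Res}_{E/F}GL_k\times H_U$. With determinants taken over $F$,
\begin{equation}\label{half}
\delta_P^{1/2}\delta_{P_H}^{-1}=|\det|^{(4a+2k-1)/2-(2a+k)}=|\det|^{-1/2}\quad\text{on } M_H .
\end{equation}
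Put $I(s)=\beta|\cdot|^s\rtimes\sigma$.

\subsection{The action of similitudes}
Fix an inert place of odd residue characteristic at which all the data are unramified and \eqref{hyp} holds. We omit it from the notation. Here $\chi$ is trivial, and $U$ and $U'$ are split.

Let $U_0$ be $U$ or $U'$, of dimension $2l$ over $E$. Let $\tilde G$ be its group of proper orthogonal similitudes. Let $\tilde H\subset\tilde G$ be the centralizer of $J$, that is, the unitary similitude group. Choose a hyperbolic $F$-basis $e_1,\dots,e_{2l},e_1^*,\dots,e_{2l}^*$ with $e_{2i}=Je_{2i-1}$.

The diagonal torus acts by $e_i\mapsto t_ie_i$ and $e_i^*\mapsto\simi\cdot t_i^{-1}e_i^*$. We write its character $\nu_0(\simi)\prod_i\nu_i(t_i)$ as $\nu=(\nu_1,\dots,\nu_{2l};\nu_0)$. Let $\II(\nu)$ be the corresponding principal series of $\tilde G$, and define $\mathrm e(\nu_i)$ by $|\nu_i|=|\cdot|^{\mathrm e(\nu_i)}$.

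\begin{lem}\label{orbits}
Assume that $0<|\mathrm e(\nu_i)|<1$ for $1\le i\le2l$. Let $D$ be the set of these $i$ with $\mathrm e(\nu_i)<0$, and put $\omega=\nu_0\prod_{i\in D}\nu_i$. Consider the space $\Hom_{H_{U_0}}(\II(\nu),\CC)$, on which $h\in\tilde H$ acts by $\ell\mapsto\ell\circ h$.
\begin{enumerate}
\item Its dimension is bounded independently of $\nu$, and it is zero if $|D|$ is odd.
\item Every eigenvalue of $h$ on it is a positive multiple of $\omega(\simi h)$.
\end{enumerate}
\end{lem}

\begin{proof}
The unitary group has finitely many orbits on the flag variety \cite{HW}, and their number bounds the dimension. The Weyl group acts by permutations and by an even number of substitutions $(\nu_i,\nu_0)\mapsto(\nu_i^{-1},\nu_0\nu_i)$. So it preserves $\omega$ and the parity of $|D|$.

The group $\tilde H$ acts through $\simi$. So it suffices to consider a non-zero form that transforms by a character $\xi\circ\simi$, and to show that $|D|$ is even and $\xi/\omega$ is positive. Filter $\II(\nu)$ by $\tilde H$-orbits. We find a Borel subgroup $B$ such that
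\begin{equation}\label{mackey}
\nu=(\xi\circ\simi)\cdot\delta_{B\cap\tilde H}\,\delta_B^{-1/2}\quad\text{on } B\cap\tilde H ,
\end{equation}
where $\nu$ has been transported to $B$.

By \cite[Lemma 2.4]{HW}, the group $B$ contains a split maximal torus $A$ stable under the involution $\iota=\mathrm{Ad}(J)$. So $J$ permutes the weight lines of $A$. It fixes none, because $d$ is not a square. It sends none to its dual line, because $\la Jx,x\ra=0$. Hence $A$ is diagonal in a hyperbolic basis with $e_{2i}=Je_{2i-1}$.

By Witt's theorem, all $E$-stable maximal isotropic subspaces are conjugate under the unitary group. The new basis therefore has the same orientation as the old one. So in the new coordinates $\nu$ becomes a Weyl conjugate $\nu'$.

The fixed torus $A^\iota$ is given by $t_{2i-1}=t_{2i}$. We compute $\delta_{B\cap\tilde H}\delta_B^{-1/2}$ on it, root by root.
\begin{itemize}
\item The positive roots $\gamma$ with $\iota\gamma<0$ are permuted by $-\iota$, so together they contribute $1$.
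\item A pair of positive roots $\gamma\ne\iota\gamma$ contributes $|\gamma|\cdot|\gamma|^{-1}=1$.
\item The fixed roots are $(t_{2i-1}t_{2i}/\simi)^{\pm1}$, and their root spaces commute with $J$. Each positive one contributes $|\gamma|^{1/2}$.
\end{itemize}
Thus \eqref{mackey} shows that $\nu_{2i-1}'\nu_{2i}'=|\cdot|^{\pm1}$ for each $i$, and that $\nu_0'/\xi$ is positive. By the assumption on exponents, $\mathrm e(\nu_{2i-1}')$ and $\mathrm e(\nu_{2i}')$ have the same sign. Hence $|D|$ is even and $\omega/\nu_0'$ is positive.
\end{proof}

\begin{prop}\label{sign}
Let $s_j\in(0,\frac12)$ tend to $\frac12$. Let $\ell_j\in\Hom_{H'}(I(s_j),\CC)$ converge on each flat section to $\ell\in\Hom_{H'}(I(\frac12),\CC)$. If $\ell(f)$ depends only on the restriction of $f$ to $H'$, then $\ell=0$.
\end{prop}

\begin{proof}
Write $\sigma$ as a quotient of the restriction to $G_U$ of some $\II(\nu)$. By \eqref{hyp} and \eqref{lrs}, Lemma \ref{orbits} applies to $\nu$. Since $\sigma$ has a non-zero $H_U$-invariant form, $|D|$ is even. Choose $\nu_0$ so that $\omega=1$.

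Write $\kappa=\kappa_1\times\dots\times\kappa_k$. Then $\beta$ is a quotient of a principal series $\II_\beta$ with characters $\kappa_i|\cdot|^{\pm1/2}$. Pull all the forms back to $\II_s=\II_\beta|\cdot|^s\rtimes\II(\nu)$, which is a principal series of the similitude group of $U'$.

For $0<s<\frac12$, Lemma \ref{orbits} applies to $\II_s$. Exactly $k$ of the new characters $\kappa_i|\cdot|^{s\pm1/2}$ have negative exponent. If $k=1$, it follows that every $\ell_j$ is zero.

Let $k=2$. Choose a unitary similitude $g_0$ of $U$ with multiplier $\varpi$. Let $h_0$ act as $1$, $g_0$ and $\varpi$ on $Y$, $U$ and $Y^*$. Since $\kappa_1\kappa_2(\varpi)=\eta(\varpi)=-1$, all eigenvalues of $h_0$ on $\Hom_{H'}(\II_{s_j},\CC)$ are negative. So $\ell_j$ is killed by a polynomial in $h_0$ of bounded degree, whose coefficients are non-negative and add up to $1$. Passing to a subsequence, we see that the same is true of $\ell$.

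On the other hand, consider the invariant forms on $\II_{1/2}$ that factor through restriction to $H'$. By \eqref{half} and Frobenius reciprocity, they form the space
\[
\Hom_{M_H}(\II_\beta\boxtimes\II(\nu),\CC)\subset\Hom_\CC\big(\II_\beta,\Hom_{H_U}(\II(\nu),\CC)\big).
\]
On it, $h_0$ acts as a positive constant times $g_0$. By Lemma \ref{orbits}, all its eigenvalues are positive. A non-zero polynomial with non-negative coefficients has no positive root, so $\ell=0$.
\end{proof}

\subsection{Holomorphy of intertwining operators}
Following the idea of Gan--Ichino \cite{GI}, we obtain local information on $\sigma$ from a theta lift in the stable range.

\begin{lem}\label{hol}
At every finite place $v$, the standard intertwining operator $M_v(z)$ on $\kappa_v|\cdot|^z\rtimes\sigma_v$ is holomorphic at $z=1$.
\end{lem}

\begin{proof}
We may replace $\sigma$ by a cuspidal representation of the full orthogonal group lying over it. For $r$ large, its theta lift to $Sp_{2r}$ is non-zero and square-integrable \cite{Li}. Let $\vartheta$ be an irreducible summand. The discriminant of $U$ is trivial. So by \eqref{theta}, the Arthur parameter of $\vartheta$ is
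\[
\psi=(\rho\boxtimes S_2)\boxplus(1\boxtimes S_{2r+1-4a}),
\]
where $S_j$ is the $j$-dimensional irreducible representation of $SL_2(\CC)$. By \cite[Theorem 1.5.2]{Ar}, the component $\vartheta_v$ lies in the local packet of $\psi_v$.

Say that a representation \emph{begins with} a real number $x$ if it embeds in some $\varrho|\cdot|^x\rtimes\pi_0$ with $\varrho$ unitary supercuspidal. We use a result of M{\oe}glin; see \cite[Proposition 8.3]{Xu}. If a member of the packet begins with $x$, then $\psi_v$ has a summand $\varrho|\cdot|^y\boxtimes S_i\boxtimes S_j$ with $x=y+\frac{i-j}2$, where $S_j$ is the Arthur factor. (The summands not of good parity enter by induction from Speh representations, and for them the statement is immediate.)

The exponents of $\rho_v$ lie in $(-\frac12,\frac12)$. So $\vartheta_v$ can begin only with $x>-1$ or with $x=2a-r$. If $\sigma_v$ begins with some $x<0$, then so does $\vartheta_v$, by Kudla's filtration \cite[Theorem 2.8]{Ku}. As $r$ can be arbitrarily large, $\sigma_v$ can begin only with $x>-1$.

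Write the Langlands data of $\sigma_v$ as $\sigma_v\hookrightarrow\Delta_1\times\dots\times\Delta_m\rtimes\sigma_0$. Here $\sigma_0$ is tempered, and the $\Delta_i\hookrightarrow\varrho_i|\cdot|^{x_i}\times\varrho_i|\cdot|^{x_i-1}\times\cdots$ are essentially square-integrable, with negative and non-decreasing central exponents. A segment with minimal $x_i$ is not linked with any earlier segment, so it can be moved to the front. Therefore every $x_i>-1$.

Let $\varrho$ be unitary supercuspidal. The operator on $\varrho|\cdot|^z\rtimes\sigma_v$ is the restriction of a product of rank one operators, acting on
\[
\varrho|\cdot|^z\times\Delta_i,\qquad\varrho|\cdot|^z\rtimes\sigma_0,\qquad\Delta_i\times\varrho^\vee|\cdot|^{-z}.
\]
The first two converge for $\mathrm{Re}\,z>0$. By the geometric lemma, the third can have a pole only if $\varrho_i|\cdot|^{x_i}\simeq\varrho^\vee|\cdot|^{-z}$, which fails at $z=1$.

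This proves the lemma when $\kappa_v$ is supercuspidal or a character. Otherwise $\kappa_v=\kappa_1\times\kappa_2$ with unitary characters $\kappa_i$. Then $M_v(z)$ is a product of two operators of the kind just treated and the convergent operator on $\kappa_1|\cdot|^z\times\kappa_2^{-1}|\cdot|^{-z}$.
\end{proof}

\section{\textbf{Eisenstein series and the central value}}
\begin{thm}\label{central}
Let $\sigma$ be a cuspidal representation satisfying \eqref{hyp}, and tempered at the archimedean places. Then $L(\frac12,\rho\times\alpha)\ne0$.
\end{thm}

Let $\EE(f,s)$ be the Eisenstein series on $G'$ attached to a $K$-finite flat section $f_s$ of $I(s)$. It is the residue along $z_1-z_2=1$ of a cuspidal Eisenstein series for $\kappa|\cdot|^{z_1}\times\kappa|\cdot|^{z_2}\rtimes\sigma$. Its only cuspidal component is therefore the constant term along the parabolic subgroup with Levi subgroup $GL_k\times GL_k\times G_U$.

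Let $M(z)$ and $N(z)$ be the operators induced by the global intertwining operators on $\kappa|\cdot|^z\rtimes\sigma$ and on $\kappa|\cdot|^{z/2}\times\kappa|\cdot|^{-z/2}$. (For $k=1$, the first replaces $\sigma$ by its outer conjugate.) The constant term is a sum of four terms. They are obtained from the constant term of $f_s$ by the following operators, and have the following exponents:
\begin{equation}\label{four}
\begin{array}{ll}
1,&(s-\frac12,\ s+\frac12),\\[2pt]
M(s+\frac12),&(s-\frac12,\ -s-\frac12),\\[2pt]
N(2s)M(s+\frac12),&(-s-\frac12,\ s-\frac12),\\[2pt]
M(s-\frac12)N(2s)M(s+\frac12),\qquad&(-s-\frac12,\ -s+\frac12).
\end{array}
\end{equation}

\begin{lem}\label{nopole}
Under the hypotheses of Theorem \ref{central}, if $L(\frac12,\rho\times\kappa)=0$, then every $\EE(f,s)$ is holomorphic at $s=\frac12$.
\end{lem}

\begin{proof}
By \eqref{hyp} and the Gindikin--Karpelevich formula,
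\[
M(z)=\frac{L^S(z-\frac12,\rho\times\kappa)}{L^S(z+\frac32,\rho\times\kappa)}\left(\frac{L^S(2z,\eta)}{L^S(2z+1,\eta)}\right)^{k-1}\bigotimes_{v\in S}M_v(z).
\]
The local operators are holomorphic at $z=1$, by Lemma \ref{hol} at finite places and by temperedness at infinite ones. Since $\kappa$ is tempered, the local factors of $L(s,\rho\times\kappa)$ are finite at $s=\frac12$. So the partial $L$-function also vanishes there, and $M(1)=0$.

The operator $N(z)$ has at most a simple pole at $z=1$, and $M(z)$ is holomorphic at $z=0$ \cite[IV.3.11, IV.3.12]{MW}. Thus all four terms in \eqref{four} are holomorphic at $s=\frac12$. An automorphic form with no cuspidal component is zero, so $\EE(f,s)$ has no pole there.
\end{proof}

Let $K_H$ be a good maximal compact subgroup of $H'(\A)$, and put
\[
C_s(f)=\int_{K_H}\int_{M_H(F)\bs M_H(\A)^1}f_s(mu)\chi(mu)\,dm\,du .
\]

\begin{lem}\label{limit}
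If $0<s<\frac12$ is not a pole of $\EE(f,s)$, then $\PP_{U'}(\EE(f,s))$ converges absolutely. If $\EE(f,s)$ is holomorphic at $s=\frac12$, then, with suitable Haar measures,
\[
\lim_{s\to\frac12^-}(1-2s)\,\PP_{U'}(\EE(f,s))=C_{1/2}(f).
\]
\end{lem}

\begin{proof}
Use the notation of Section 3 for $U'$, and put $|y|=\sum_j|y_j|$ and $y'=\sum_{j\ne k}y_j$. Given an exponent $(z_1,z_2)$, form the sequence consisting of $k$ copies of $\mathrm{Re}\,z_1$, then $k$ copies of $\mathrm{Re}\,z_2$, then zeros. Let $w_j$ be the sum of its first $2j$ terms.

An automorphic form is bounded on a Siegel set in terms of its cuspidal exponents \cite[Lemma I.4.1]{MW}. By \eqref{mod}, the function $|\EE(f,s)|\delta_H^{-1}$ is thus bounded on $\Sg$ by a polynomial in $|y|$ times the sum, over the four exponents, of
\[
\exp\Big(\sum_j(w_j-j)y_j\Big).
\]
For the constant term $\EE_P$ along $P$, the difference $\EE_P(f,s)-f_s$ satisfies the same bound with the first exponent omitted.

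Let $0<s\le\frac12$. For the first exponent, $w_j=2ks$ when $j\ge k$, and $w_j\le0$ when $j<k$. For the other three, $w_j\le0$ for every $j$. This proves the convergence for $s<\frac12$.

Now assume holomorphy at $s=\frac12$. For complex $s$ near $\frac12$, we get on $\Sg$
\begin{equation}\label{bounds}
|\EE(f,s)|\delta_H^{-1}\ll e^{-y'+|y|/10},\qquad|\EE_P(f,s)-f_s|\delta_H^{-1}\ll e^{-y'-y_k+|y|/10}.
\end{equation}
These bounds are uniform in $s$. Indeed, for each $s$ in a small disc they hold with $20$ in place of $10$. Both families are holomorphic and of moderate growth, locally uniformly in $s$. Take the logarithm of the ratio of the two sides, divide it by $|y|$, and apply Hartogs' lemma on sequences of subharmonic functions.

Let $\Sg_T\subset\Sg$ be defined by $y_k\ge\max(T,y')$. For $T$ large, reduction theory shows that $\Omega=P_H(F)\bs P_H(F)\Sg_T$ injects into $[H']$. The complement of its image is covered by $\Sg\setminus\Sg_T$, on which $|y|\le2y'+O(1)$. On $\Sg_T$, the function $\EE-\EE_P$ decreases rapidly, uniformly in $s$ \cite[I.2.10]{MW}. Together with \eqref{bounds}, this gives
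\[
\PP_{U'}(\EE(f,s))=\int_\Omega f_s(h)\chi(h)\,dh+O(1)\qquad(s\to\tfrac12^-).
\]

Put $t=x_1+\dots+x_k$, and let $\Omega'\supset\Omega$ be the subset $t\ge0$ of $P_H(F)\bs H'(\A)$. On a Siegel set for $P_H$, the exponent of $\beta$ and \eqref{mod} give $|f_s|\delta_H^{-1}\ll e^{(2s-1)t-y'}$. On the part of that Siegel set covering $\Omega'\setminus\Omega$, we have $0\le t\ll1+|y'|$. So replacing $\Omega$ by $\Omega'$ changes the integral by $O(1)$. By \eqref{half}, the integral over $\Omega'$ is
\[
C_s(f)\int_0^\infty e^{(2s-1)t}\,dt=\frac{C_s(f)}{1-2s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{central}]
We first show that $C_{1/2}\ne0$. By Lemma \ref{speh} and \eqref{hyp}, some $\varphi\in\beta\boxtimes\sigma$ has $(M_H,\chi)$-period equal to $1$. By \eqref{half}, the value $C_{1/2}(f)$ is the integral over $P_H(\A)\bs H'(\A)$ of $\chi$ times the $M_H$-period of $f_{1/2}$.

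Let $N^-$ be the unipotent radical opposite to $P$, and let $S$ be large. Take a section that is spherical outside $S$, and at $S$ is supported on $PN^-$ and equals $b(n)\varphi$ on $N^-$. Here $b\in C_c^\infty(N^-(F_S))$ is non-negative with $b(1)>0$. Computing on the open cell of $P_H\bs H'$, we see that $C_{1/2}$ takes on this section a positive multiple of the value
\[
\int_{(N^-\cap H')(F_S)}b(n)\,dn>0 .
\]
By continuity, $C_{1/2}(f)\ne0$ for some factorizable $K$-finite $f$.

Suppose that $L(\frac12,\rho\times\kappa)=0$. Choose an inert place $v$ as in Section 8.1, and write $f=f_v\otimes f^v$. Choose $s_j\to\frac12^-$ avoiding the countably many poles of the series $\EE(f_v'\otimes f^v,s)$, as $f_v'$ varies. Then
\[
\ell_j(f_v')=(1-2s_j)\,\PP_{U'}\big(\EE(f_v'\otimes f^v,s_j)\big)
\]
is an $H'(F_v)$-invariant form on $I_v(s_j)$.

By Lemmas \ref{nopole} and \ref{limit}, these forms converge to $\ell(f_v')=C_{1/2}(f_v'\otimes f^v)$. This form is non-zero and depends only on the restriction of $f_v'$ to $H'(F_v)$. That contradicts Proposition \ref{sign}. Hence $L(\frac12,\rho\times\kappa)\ne0$ for every cuspidal constituent $\kappa$ of $\alpha$.
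\end{proof}

\section{\textbf{Proof of the Main Theorem}}
\begin{proof}
Theorem \ref{traces} and Proposition \ref{split} give a decomposition $\tau=\tau'\boxplus\tau''$ with $\deg\tau'=2a$. Then $\deg\tau''=2n-2a=2b$, which proves (i).

Put $U=W^+$ if $n$ is odd, and $U=W$ if $n$ is even, so that $\dim_EU=2a$. The same two results give an irreducible $\sigma\subset L^2([G_U])$ satisfying \eqref{hyp} with $\rho=\tau'$. If $V$ is totally definite, then so is $U$, and $G_U(F_\infty)$ is compact. So $\sigma$ is cuspidal and tempered at infinity. Theorem \ref{central} now gives $L(\frac12,\tau'\times\alpha)\ne0$, which proves (ii).
\end{proof}

\end{document}
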